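# The smoothness threshold in Lazutkin's theorem on billiard caustics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how smooth a convex billiard table must be for Lazutkin's theorem to hold. If the boundary has positive curvature and is of class $C^s$ with $s>7/2$, then convex caustics accumulate at the boundary and fill asymptotically all of a thin collar. On the other hand, every smooth table with positive curvature can be perturbed to a $C^{7/2}$ table with positive curvature and no caustic near its boundary.

## 1. Introduction

The simplest billiard table is a disc. There a trajectory meets the boundary at a constant angle, and all its segments touch one concentric circle. A closed convex curve inside a table is called a *caustic* if every line tangent to it is reflected into another line tangent to it. A caustic is a barrier: a trajectory that starts along the boundary, outside the caustic, stays outside for all time. In a disc or an ellipse, caustics foliate a neighbourhood of the boundary.

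In 1973 Lazutkin [9] proved that much of this picture survives in every sufficiently smooth table with positive curvature. Caustics accumulate at the boundary and cover a set of positive area. His proof used 553 derivatives. In 1982 Douady [4] reduced the requirement to $C^6$, and the conjecture that four derivatives suffice is usually attributed to him.

Four is also the natural limit of the usual method. The billiard map has one derivative fewer than the boundary, and Herman [6] showed that an invariant curve of a twist map with a rotation number fixed in advance can be destroyed by $C^{3-\varepsilon}$-small perturbations. See [2, 11] for the corresponding theory in finite smoothness.

In the opposite direction, Mather [10] showed that one point of zero curvature excludes all caustics. Hubacher [7] showed that a jump of the curvature excludes them near the boundary. Halpern [5] built a $C^2$ table with positive curvature in which a trajectory converges to the boundary in finite time, and proved that this is impossible when the third derivative is bounded. We know of no earlier counterexample of class $C^3$ with positive curvature.

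*How many derivatives does Lazutkin's theorem need?*

We prove that the theorem holds in the class $C^s$ if and only if $s>7/2$.

The use of analytic smoothing in the existence proof follows the work of Shen, Chen and Yuan [13] on impulsive Duffing equations, which builds on Yuan [15]. One splits the rough data, at a scale tied to the region of phase space, into an analytic part and a small remainder. The symplectic transformations are built from the analytic part, and the terms left over are estimated through each transformation in turn. Our proof has a similar structure, but uses none of the theorems of those papers.

The gain of half a derivative by averaging over frequencies appears in Lai's recent work [8] on the Duffing equation, as does the use of quadratic phases to show that no more can be gained. That equation is smooth in the phase variables, so one choice of annulus followed by a classical twist theorem is enough. The billiard map is itself rough. The frequency must therefore be selected again at every scale, in coordinates that depend on the frequency. Section 7 deals with this difficulty.

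## 2. Statement of results

We write $\|t\|$ for the distance from $t$ to $\mathbf Z$. The mean and the Fourier coefficients of a 1-periodic function are $\bar f$ and $\hat f(k)$. For a holomorphic function, $|f|_r$ is its supremum on the strip where all imaginary parts are at most $r$ in modulus. For non-integer $s$, $C^s$ is the Hölder class. Our hypothesis on the boundary is the following.

**(H$_s$)** $\Gamma$ is a closed convex plane curve of class $C^s$ with strictly positive curvature.

Let $H$ be the support function of $\Gamma$, and put $e(\varphi)=(\cos\varphi,\sin\varphi)$. An oriented line that meets the interior of the table has an equation
$$z\cdot e(\varphi)=H(\varphi)-y$$
and direction $e'(\varphi)$. We call $y>0$ its *depth*. The billiard map acts on the cylinder of these lines. An *invariant curve* is a homotopically nontrivial Jordan curve in this cylinder that is mapped onto itself. The tangent lines of a caustic form such a curve.

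**Theorem 2.1.** *Suppose that (H$_s$) holds for some $s>7/2$. Then the table contains a family of disjoint nested caustics, each a $C^2$ curve with positive curvature, with the following properties.*

*(i) On the tangent lines of each caustic, the billiard map is $C^1$-conjugate to an irrational rotation.*

*(ii) The points of the table that are within distance $t$ of $\Gamma$ and lie on none of these caustics have area $o(t)$ as $t\to0$.*

**Theorem 2.2.** *Let $\Gamma_0$ satisfy (H$_\infty$) and let $r<7/2$. There are a curve $\Gamma$ satisfying (H$_{7/2}$) and a number $y_*>0$ such that no invariant curve of the billiard in $\Gamma$ contains a line of depth less than $y_*$. In particular, some neighbourhood of $\Gamma$ meets no caustic.*

*The curve $\Gamma$ can be taken $C^\infty$ outside an arbitrarily short arc, with support function arbitrarily $C^r$-close to that of $\Gamma_0$.*

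**Remark 2.1.** Theorem 2.1 contains the conjectured case $C^4$. It also shows that no billiard satisfying (H$_s$) with $s>7/2$ is ergodic.

**Remark 2.2.** The rotation numbers in Theorem 2.1 depend on $\Gamma$. This is why Herman's examples are no obstacle. Theorem 2.2 makes no claim about caustics far from the boundary.

**Remark 2.3.** Chirikov's overlap criterion [3] gives a heuristic explanation of the exponent. Let $\hat\rho(q)$ be the Fourier coefficients of the radius of curvature in Lazutkin's parameter. The resonances with rotation numbers $1/q$ and $1/(q+1)$ overlap when $|\hat\rho(q)|$ exceeds a multiple of $q^{-2}$. Under (H$_s$) an individual coefficient can be as large as $q^{2-s}$. By Parseval's identity, a typical one is only $O(q^{3/2-s})$.

## 3. Properties of the billiard map

Assume (H$_s$) with $s>3$. The radius of curvature $\rho=H+H''$ belongs to $C^{s-2}$, so $H\in C^s$.

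Suppose a line is reflected at the point $H(\psi)e(\psi)+H'(\psi)e'(\psi)$, at an angle $\vartheta\in(0,\pi)$. It arrives with $\varphi=\psi-\vartheta$ and leaves with $\varphi_1=\psi+\vartheta$. We use the generating function of Bialy and Mironov [1], with its sign changed and a coboundary added:
$$\mathcal L(\varphi,\varphi_1)=\int_\varphi^{\varphi_1}H-2H(\psi)\sin\vartheta=\int_{-\vartheta}^{\vartheta}\rho(\psi+t)\bigl(1-\cos(\vartheta-|t|)\bigr)\,dt.\tag{3.1}$$
The second form follows by integration by parts. Taking the scalar products of the reflection point with $e(\varphi)$ and $e(\varphi_1)$, we find the depths of the two lines:
$$y=-\partial_1\mathcal L=\int_0^\vartheta\rho(\varphi+t)\sin t\,dt,\qquad y_1=\partial_2\mathcal L=\int_0^\vartheta\rho(\varphi_1-t)\sin t\,dt.\tag{3.2}$$

Since $-\partial_1\partial_2\mathcal L=\frac12\rho(\psi)\sin\vartheta>0$, the billiard map is an area-preserving $C^1$ twist map. Birkhoff's theorem [6, Vol. 1, Ch. I] states that every invariant curve of such a map is a Lipschitz graph $y=y(\varphi)$. The following facts are classical.

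**Lemma 3.1.** *Let $y=y(\varphi)$ be an invariant curve, and let $R:\varphi\mapsto\varphi_1$ be the induced increasing homeomorphism of $\mathbf R$.*

*(i) Every finite piece of an orbit of $R$ minimizes $\sum\mathcal L(\varphi_j,\varphi_{j+1})$ among sequences with the same ends, the same length, and increments in $(0,2\pi)$.*

*(ii) If $y\in C^2$ and $\rho-y-y''>0$, then $H-y$ is the support function of a $C^2$ caustic with radius of curvature $\rho-y-y''$.*

**Proof.** Let $Y'=y$ and $G=\mathcal L(\varphi,\varphi_1)+Y(\varphi)-Y(\varphi_1)$. Then
$$\partial_2G=\partial_2\mathcal L(\varphi,\varphi_1)-\partial_2\mathcal L(R^{-1}\varphi_1,\varphi_1)$$
has the sign of $R^{-1}\varphi_1-\varphi$. So $G(\varphi,\cdot)$ has its unique minimum at $R\varphi$. There $\partial_1G$ vanishes too, so the minimum value does not depend on $\varphi$. This proves (i). In (ii), the lines of the invariant curve are exactly the tangent lines of the convex curve with support function $H-y$. ∎

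## 4. Approximation lemma

We use analytic smoothing in the following standard form; see [11, 12].

**Lemma 4.1** (Jackson–Moser–Zehnder). *There are convolution operators $\mathcal S_r$, $0<r\le1$, that take bounded continuous functions on $\mathbf R^d$ to real entire functions and have the following properties. For non-integer $s>0$ and $0<r'\le r$,*
$$|\mathcal S_rf|_r\le C\|f\|_{C^0},\qquad \|\mathcal S_rf\|_{C^s}\le C\|f\|_{C^s},$$
$$\|\mathcal S_rf-f\|_{C^0}+|\mathcal S_rf-\mathcal S_{r'}f|_{r'}\le Cr^s\|f\|_{C^s}.$$
*On $\mathbf R^d$ one also has $|\partial^\alpha\mathcal S_rf|\le C_\alpha r^{s-|\alpha|}\|f\|_{C^s}$ for $|\alpha|>s$.*

Being convolutions, these operators preserve periodicity and zero mean.

In Sections 5–8 we assume, without loss, that $7/2<s<4$. The number $N$ is a large power of 2. Constants depend only on $s$ and $\Gamma$, and $o(1)$ refers to $N\to\infty$, uniformly in all other parameters.

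## 5. Action-angle variables

We study trajectories with about $N$ reflections per turn. Lazutkin's parameter $\int\rho^{1/3}d\varphi$ is less smooth than $H$, so we form it from a smoothed table. Put
$$H_N=\mathcal S_{1/N}H,\qquad\rho_N=H_N+H_N'',\qquad\lambda_N=\int_0^{2\pi}\rho_N^{1/3}\,d\varphi,$$
and introduce the variables
$$x=\frac1{\lambda_N}\int_0^\varphi\rho_N^{1/3},\qquad \eta=\frac{4N}{\lambda_N^2}\,\rho_N(\varphi)^{-1/3}\,y.\tag{5.1}$$
Then $\eta\,dx=4N\lambda_N^{-3}y\,d\varphi$, so the billiard map has the generating function $4N\lambda_N^{-3}\mathcal L$ in these variables. As $N\to\infty$, $\lambda_N$ tends to $\lambda=\int_0^{2\pi}\rho^{1/3}$.

**Lemma 5.1.** *For $\frac1{2N}\le x_1-x\le\frac3N$, this generating function equals*
$$L(x,x_1)=\frac N6(x_1-x)^3+P(x,x_1).$$
*Here $P$ is defined on $\mathbf R^2$, satisfies $P(x+1,x_1+1)=P(x,x_1)$, and*
$$\|P\|_{C^0}\le CN^{-s},\qquad\|P\|_{C^s}\le C.$$

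**Proof.** We work where $N\vartheta$ lies in a fixed compact subinterval of $(0,\infty)$. Write $f=O_N(a)$ if the rescaled function $f(\cdot/N)$ has $C^s$ norm at most $Ca$ there.

By Lemma 4.1 and interpolation, $H-H_N=O_N(N^{-s})$. The first expression in (3.1) is linear in $H$, and shows that $H-H_N$ contributes $O_N(N^{-1-s})$ to $\mathcal L$.

For $f=\rho_N$ and for $f=\rho_N^{1/3}$, Lemma 4.1 gives
$$\|f\|_{C^1}\le C,\qquad |f^{(j)}|\le C_jN^{j+2-s}\quad(j\ge2).\tag{5.2}$$
By Taylor's formula, uniformly for $0\le u\le1$,
$$f(\psi+u\vartheta)+f(\psi-u\vartheta)-2f(\psi)=O_N(N^{2-s}).$$
The kernel in (3.1) is even, and $N^{-2}\le N^{2-s}$. Hence $H_N$ contributes $\frac13\vartheta^3\bigl(\rho_N(\psi)+O_N(N^{2-s})\bigr)$ to $\mathcal L$. Likewise
$$\lambda_N(x_1-x)=2\vartheta\bigl(\rho_N(\psi)^{1/3}+O_N(N^{2-s})\bigr).$$
Therefore $\mathcal L=\frac1{24}\lambda_N^3(x_1-x)^3+O_N(N^{-1-s})$.

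By (5.2), the symbol $O_N$ has the same meaning in the variables $\varphi$ and $x$. We multiply by $4N\lambda_N^{-3}$ and cut off the remainder with a smooth function of $N(x_1-x)$. ∎

## 6. Some symplectic transformations

Fix
$$\kappa=\frac{s-7/2}{10},\qquad\tau=1+\kappa,\qquad\beta=\frac\kappa8,\qquad\delta=\frac{\kappa^2}{100}.$$
For $m\in\mathbf Z$ put
$$\sigma_m=N^{-(1+\delta)^{m+1}},\qquad K_m=1/\sigma_{m+1},\qquad\epsilon_m=\sigma_m^{7/2+9\kappa},$$
and let $\ell_m$ be the largest power of 2 not exceeding $\sigma_m^{2+2\kappa}$. Then
$$\ell_mK_m^{\tau+1}\le\sigma_m^{3\kappa/4},\qquad \ell_m/\ell_{m+1}\le2\sigma_m^{-3\delta}.\tag{6.1}$$

For $m\ge0$ define
$$P_0=0,\qquad P_{m+1}=\mathcal S_{4\sigma_m}P,\qquad W_m=P_{m+1}-P_m,\qquad L_m=\tfrac N6(x_1-x)^3+P_m.$$
Since $\sigma_{-1}=1/N$, Lemmas 4.1 and 5.1 give
$$|W_m|_{4\sigma_m}\le C\sigma_{m-1}^s\le\epsilon_m.\tag{6.2}$$
By Cauchy's estimates, the derivatives of $P_{m+1}$ up to order three are $O(N^{-1/2})$ on the strip of width $3\sigma_m$, and $P_m\to P$ in $C^3(\mathbf R^2)$.

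Let $J=[1/N,2/N]$. Let $\mathcal D$ be the compact set of $\omega\in J$ such that
$$\|k\omega\|\ge\max(|k|,N)^{-1-\kappa/2}\quad\text{for all }k\ne0.$$

**Lemma 6.1.** *The set $J\setminus\mathcal D$ has measure $o(1/N)$. For $\omega\in\mathcal D$ the following hold.*

*(i) $\sum_{0<|k|\le K}\|k\omega\|^{-1}\le K^\tau$ for every $K\ge N$.*

*(ii) If $0<r\le\min(r',1/N)$, the zero-mean solution of $u(\theta+\omega)-u(\theta)=f(\theta)-\bar f$ satisfies $|u|_{r'-r}\le Cr^{-\tau}|f|_{r'}$.*

*(iii) If $\bar f=0$, $\|f\|_{C^{2\beta}}\le C$ and $|f|\le CN^{-2\beta}$, then $\bigl|\sum_{i=0}^{j-1}f(\theta+i\omega)\bigr|\le C'j^{1-\beta}$ for all $j\ge1$.*

**Proof.** For $0<k\le N/4$ the defining condition holds on all of $J$. For $k>N/4$ it removes a proportion at most $C\max(k,N)^{-1-\kappa/2}$ of $J$. These proportions sum to $O(N^{-\kappa/2})$.

The points $k\omega$ with $|k|\le K$ are $(2K)^{-1-\kappa/2}$-separated modulo 1. So the sum in (i) is at most $CK^{1+\kappa/2}\log K\le K^\tau$. Part (ii) follows from (i) by Fourier series.

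Part (iii) is immediate for $j\le N^2$. For $j>N^2$, take $r=j^{-1/2}$ and apply (ii) to $\mathcal S_rf$. The sum is then at most $C(jr^{2\beta}+r^{-\tau})\le Cj^{1-\beta}$. ∎

An *interval of level $m$* is a dyadic interval $Q$ of length $\ell_m$ that meets $\mathcal D$. Only levels with $\ell_m\le1/N$ will occur. In each such interval we fix a point $\omega_Q\in Q\cap\mathcal D$. The *children* of $Q$ are the intervals of level $m+1$ contained in it.

We shall call certain intervals *active*. To each active $Q$ of level $m\ge0$ we attach functions $h_Q$ and $S_Q$. They are holomorphic on the strip of width $2\sigma_m$ and real on $\mathbf R$, and $h_Q-\mathrm{id}$ and $S_Q'$ are 1-periodic. As in KAM theory in configuration space [12], the symplectic transformation
$$x=h_Q(\theta),\qquad\eta=\bigl(S_Q'(\theta)+I\bigr)/h_Q'(\theta)$$
changes the generating function $L_m$ into
$$G_Q(\theta,\theta_1)=L_m(h_Q(\theta),h_Q(\theta_1))+S_Q(\theta)-S_Q(\theta_1).$$

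Put $A_Q(\theta)=G_Q(\theta,\theta+\omega_Q)$ and $B_Q(\theta)=\partial_2G_Q(\theta,\theta+\omega_Q)$. If $A_Q$ were constant and $B_Q$ zero, the circle $I=0$ would be invariant. We require instead
$$|A_Q-\overline{A_Q}|_{\sigma_m}\le\ell_m^2\sigma_m^{-\kappa/2},\qquad|B_Q|_{\sigma_m}\le\ell_m\sigma_m^{\kappa/2}.\tag{6.3}$$
If $m\ge1$ and $Q_-$ is the parent of $Q$, we also require
$$|h_Q-h_{Q_-}|_{2\sigma_m}\le\sigma_m^{1+\kappa/2}.\tag{6.4}$$

All intervals of level $m\le0$ are active, with $h_Q=\mathrm{id}$. At level 0 we take $S_Q=\frac N2\omega_Q^2\theta$, so that (6.3) holds. Summing (6.4) over the ancestors of $Q$ and using Cauchy's estimates gives
$$|h_Q'-1|_{\sigma_m}\le CN^{-\kappa/2},\qquad\|h_Q'\|_{C^{2\beta}(\mathbf R)}\le C.\tag{6.5}$$

For an active $Q$ of level $m$ and for $n\ge\max(m,0)$, define
$$F_Q^n(\theta)=W_n\bigl(h_Q(\theta),h_Q(\theta+\omega_Q)\bigr),\qquad
\mathcal N_Q^n(f)^2=\sum_{0<|k|\le K_n}\frac{k^2|\hat f(k)|^2}{\|k\omega_Q\|+\ell_m|k|}.$$
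By (6.2) and (6.5), $|F_Q^n|_{\sigma_n}\le\epsilon_n$. An active interval of level $m\ge0$ is called *good* if
$$\mathcal N_Q^m(F_Q^m)\le K_m^{1+2\kappa}\epsilon_m.\tag{6.6}$$
The active intervals of level $m+1$ are the children of the good intervals of level $m$. The next lemma constructs their data. Write $\eta_Q=(S_Q\circ h_Q^{-1})'$ for the function whose graph is the circle $I=0$.

**Lemma 6.2.** *Let $Q$ be a good interval of level $m\ge0$, and let $Q_+$ be a child of $Q$. Put $\omega=\omega_Q$ and $\omega_+=\omega_{Q_+}$. There are functions $S_{Q_+}$ and $h_{Q_+}=h_Q\circ\Psi$, where $\Psi=\mathrm{id}+w$ and $w$ is periodic, that satisfy (6.3) and (6.4) at level $m+1$. On the real axis:*

*(a) $|w'|\le1/10$ and $|\Psi(\theta+\omega_+)-\Psi(\theta)-\omega|\le C\ell_m$;*

*(b) $|w(\theta+j\omega_+)-w(\theta)|\le C\ell_m\bigl(j^{1-\beta}+j\sigma_m^{\kappa/2}\bigr)$ for all $j\ge1$;*

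*(c) $|\eta_{Q_+}-\eta_Q|\le C\ell_m$ and $\|\eta_{Q_+}-\eta_Q\|_{C^2}\le\sigma_m^\kappa$.*

**Proof.** We drop the indices $m$ and $Q$, and write $\sigma_+=1/K$.

*Step 1.* Let $T$ be the zero-mean solution of
$$T(\theta+\omega)-T(\theta)=A+F-\overline{A+F}.$$
We claim that
$$|T'|_{8\sigma_+}\le C\ell\sigma^{\kappa/2}.\tag{6.7}$$
By (6.3) and Lemma 6.1(ii), the contribution of $A$ is at most $C\sigma^{-\tau-1}\ell^2\sigma^{-\kappa/2}\le C\ell\sigma^{\kappa/2}$.

For $0<|k|\le K$, Lemma 6.1(i) and (6.1) give $\|k\omega\|\ge K^{-\tau}\ge\ell|k|$. By the Cauchy–Schwarz inequality, Lemma 6.1(i) and (6.6),
$$\sum_{0<|k|\le K}\frac{|k||\hat F(k)|}{\|k\omega\|}\le2K^{\tau/2}\mathcal N(F)\le2K^{3/2+5\kappa/2}\sigma^{7/2+9\kappa}\le\ell\sigma^{\kappa/2}.$$
This controls these modes on the strip of width $8/K$. The modes $|k|>K$ contribute less than any power of $\sigma$, because $|\hat F(k)|\le e^{-2\pi\sigma|k|}$ and $K\sigma=\sigma^{-\delta}$. This proves (6.7).

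*Step 2.* Put
$$G(\theta,\theta_1)=L_{m+1}(h(\theta),h(\theta_1))+(S+T)(\theta)-(S+T)(\theta_1).$$
Then $G(\theta,\theta+\omega)$ is constant. By (6.2), (6.3) and (6.7), the function $b(\theta)=\partial_2G(\theta,\theta+\omega)$ satisfies $|b|_{8\sigma_+}\le C\ell\sigma^{\kappa/2}$. Moreover,
$$-\partial_1\partial_2G=h'(\theta)h'(\theta_1)\Bigl[N\bigl(h(\theta_1)-h(\theta)\bigr)-\partial_1\partial_2P_{m+1}\bigl(h(\theta),h(\theta_1)\bigr)\Bigr].\tag{6.8}$$
This is bounded on the strip of width $\sigma$ as long as $|\theta_1-\theta|\le3/N$.

Let $M(\theta)$ be its value at $\theta_1=\theta+\omega$. We have $h(\theta+\omega)-h(\theta)=\int_0^\omega h'(\theta+t)\,dt$ and $1\le N\omega\le2$. So (6.5) gives
$$|M-N\omega|_\sigma\le CN^{-\kappa/2},\qquad\|M\|_{C^{2\beta}(\mathbf R)}\le C.\tag{6.9}$$
Integrate $\partial_1\partial_2G$ in the first variable from $\theta+v$ to $\theta$, and use Cauchy's estimates. For $|\operatorname{Im}\theta|\le6\sigma_+$ and $|v|\le\sigma_+$ this yields
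$$\partial_2G(\theta,\theta+\omega+v)=b(\theta+v)+M(\theta)v+O(|v|^2/\sigma).\tag{6.10}$$

*Step 3.* Put $\nu=\omega_+-\omega$ and
$$v(\theta)=\frac{\xi-b(\theta)}{M(\theta)},$$
where the real constant $\xi$ is chosen so that $\bar v=\nu$. Then $|\xi|+|v|_{8\sigma_+}\le C\ell$. Let $w$ be the zero-mean solution of $w(\theta+\omega_+)-w(\theta)=v(\theta)-\nu$. By Lemma 6.1(ii) and (6.1),
$$K|w|_{7\sigma_+}+|w'|_{6\sigma_+}\le C\ell K^{\tau+1}\le C\sigma^{3\kappa/4}.$$
Define
$$h_{Q_+}=h\circ\Psi,\qquad S_{Q_+}=(S+T+\xi\,\mathrm{id})\circ\Psi.$$
The bound on $w$ gives (6.4). Since $\Psi(\theta+\omega_+)=\Psi(\theta)+\omega+v(\theta)$, it also gives (a).

We have $G_{Q_+}(\theta,\theta_1)=G(\Psi\theta,\Psi\theta_1)-\xi(\Psi\theta_1-\Psi\theta)$. By (6.10), on the strip of width $\sigma_+$,
$$A_{Q_+}=\text{const}+O(\ell^2),$$
$$B_{Q_+}=\Psi'(\theta+\omega_+)\bigl[b(\Psi\theta+v)+M(\Psi\theta)v-\xi+O(\ell^2/\sigma)\bigr].$$
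Since $b(\theta)+M(\theta)v(\theta)-\xi=0$, Cauchy's estimates bound the bracket by
$$C\ell K(|w|+\ell)\le C\ell\sigma^{3\kappa/4}.$$
By (6.1) and the choice of $\delta$, these two bounds imply (6.3) at level $m+1$ when $N$ is large.

*Step 4.* We have
$$v-\nu=\xi\bigl(M^{-1}-\overline{M^{-1}}\bigr)+O(\ell\sigma^{\kappa/2}).$$
By (6.9), Lemma 6.1(iii) applies to $M^{-1}-\overline{M^{-1}}$. Summing along the rotation by $\omega_+$ gives (b).

Finally, $\eta_{Q_+}-\eta_Q=\bigl((T'+\xi)/h'\bigr)\circ h^{-1}$. Its $j$-th derivative is $O(\ell K^j)$ for $j\le2$, and $\ell K^2\le\sigma^{3\kappa/2}$. This gives (c). ∎

For $m<0$, properties (a) and (b) hold trivially with $\Psi=\mathrm{id}$.

## 7. Estimates of the remainder under symplectic transformations

We now show that most active intervals are good. If $F_Q^n$ did not depend on $Q$, this would follow by averaging the small divisors over $\omega$. Since it does depend on $Q$, we follow the fixed remainder $W_n$ through the earlier transformations and average one level at a time.

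Fix $n\ge0$, and omit the index $n$ from $K_n$, $\epsilon_n$, $F_Q^n$ and $\mathcal N_Q^n$. Let $m_0$ be the least integer with $\ell_{m_0}\le K^{-1-\kappa}$. Then
$$m_0\le n,\qquad \ell_{m_0}\ge\tfrac12K^{-1-\kappa-2\delta},\qquad\sigma_{m_0}\le K^{-1/3}.$$
The last inequality shows that $n-m_0\le C$. For $m_0\le m<n$ we have, using (6.1),
$$K\ell_m\le K^{-\kappa},\qquad\ell_m\le K^{\kappa\beta}\ell_{m+1},\qquad\sigma_m^{\kappa/2}\le K^{-\kappa\beta}.\tag{7.1}$$
For $Q$ of level $m$, Parseval's identity gives the crude bound
$$\mathcal N_Q(f)^2\le(K/\ell_m)\sup|f|^2.\tag{7.2}$$

**Lemma 7.1.** *Let $Q$ have level $m$, where $m_0\le m<n$, and let $Q_+$ be an active child of $Q$. Then*
$$\mathcal N_{Q_+}(F_{Q_+})\le C\,\mathcal N_{Q_+}(F_Q)+CK\epsilon.$$

**Proof.** Write $\ell=\ell_m$ and $\ell_+=\ell_{m+1}$. For a periodic function $\phi$ put
$$\|\phi\|_*^2=\sum_k\bigl(\|k\omega_+\|+\ell_+|k|\bigr)|\hat\phi(k)|^2.$$
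We first prove that every trigonometric polynomial $\phi$ of degree at most $K$ satisfies
$$\|\phi\circ\Psi^{-1}\|_*\le C\|\phi\|_*.\tag{7.3}$$

The sum $\sum|k||\hat\phi(k)|^2$ is comparable to
$$\iint\frac{|\phi(a)-\phi(a')|^2}{\|a-a'\|^2}\,da\,da'.$$
It therefore changes by at most a constant factor under composition with $\Psi^{-1}$.

For the other part of the norm we use the identity $\sum_{j\ge1}j^{-2}|e^{2\pi ijt}-1|^2=2\pi^2\|t\|(1-\|t\|)$. For every periodic function it gives
$$\sum_k\|k\omega_+\||\hat\phi(k)|^2\asymp\sum_{j\ge1}j^{-2}\|\phi(\cdot+j\omega_+)-\phi\|_{L^2}^2.\tag{7.4}$$
Put $U_j(\theta)=\Psi^{-1}(\Psi(\theta)+j\omega_+)$. By a change of variables, the $j$-th norm in (7.4) for $\phi\circ\Psi^{-1}$ is at most $C\|\phi\circ U_j-\phi\|_{L^2}$.

By Lemma 6.2(a),(b) and (7.1), we have $\frac12\le U_j'\le2$ and
$$|U_j(\theta)-\theta-j\omega_+|\le d_j:=C\ell\bigl(j^{1-\beta}+jK^{-\kappa\beta}\bigr).$$
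Every convex combination of $U_j$ and the translation by $j\omega_+$ also has derivative in $[\frac12,2]$. Hence
$$\|\phi\circ U_j-\phi(\cdot+j\omega_+)\|_{L^2}\le C\min\bigl(\|\phi\|_{L^2},\,d_j\|\phi'\|_{L^2}\bigr).$$
Apply the first bound to the modes $|k|>1/d_j$ and the second to the remaining modes. This gives
$$\|\phi\circ U_j-\phi(\cdot+j\omega_+)\|_{L^2}^2\le C\sum_k\min(1,|k|d_j)^2|\hat\phi(k)|^2.$$

For $0<t\le1$, splitting each sum where the minimum changes shows that
$$\sum_jj^{-2}\min(1,tj^{1-\beta})^2\le Ct^{1+\beta},\qquad\sum_jj^{-2}\min(1,tj)^2\le Ct.$$
Thus for $|k|\le K$, by (7.1),
$$\sum_jj^{-2}\min(1,|k|d_j)^2\le C|k|\ell\bigl((K\ell)^\beta+K^{-\kappa\beta}\bigr)\le C|k|\ell_+.$$
Together with (7.4), this proves (7.3).

Now $2\pi\mathcal N_{Q_+}(f)$ is the supremum of $|\int f'\phi|$ over trigonometric polynomials $\phi$ of degree at most $K$ with $\|\phi\|_*\le1$. Also
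$$\int(f\circ\Psi)'\,\phi=\int f'\cdot(\phi\circ\Psi^{-1}).$$
So if $f$ is a trigonometric polynomial of degree at most $K$, then (7.3) gives $\mathcal N_{Q_+}(f\circ\Psi)\le C\mathcal N_{Q_+}(f)$.

Take for $f$ the truncation of $F_Q$ at degree $K$. Since $|F_Q|_{\sigma_n}\le\epsilon$, the tail is smaller than $\epsilon$ times any power of $1/K$. By Lemma 6.2(a) and Cauchy's estimate for $W_n$,
$$F_{Q_+}=F_Q\circ\Psi+O(K\epsilon\ell)=f\circ\Psi+O(K\epsilon\ell).$$
By (7.2) and (7.1), the squared norm of the error is at most
$$CK^2\epsilon^2(K\ell)(\ell/\ell_+)\le CK^2\epsilon^2.\qquad∎$$

**Lemma 7.2.** *The active intervals of level $n$ that are not good have total length at most $N^{-1}K_n^{-2\kappa}$.*

**Proof.** Let $\Sigma_m$ be the sum of $\ell_m\mathcal N_Q(F_Q)^2$ over the active intervals $Q$ of level $m$. By (7.2),
$$\Sigma_{m_0}\le2N^{-1}K^{2+\kappa+2\delta}\epsilon^2.$$

Let $Q$ have level $m$, where $m_0\le m<n$, and let $0<|k|\le K$. With the notation of the previous proof,
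$$\sum_{Q_+\subset Q}\frac{\ell_+}{\|k\omega_{Q_+}\|+\ell_+|k|}\le2\int_Q\frac{d\omega}{\|k\omega\|+\ell_+|k|}\le\frac{C\ell\log K}{\|k\omega_Q\|+\ell|k|}.$$
The last inequality is clear if $\|k\omega_Q\|\ge2\ell|k|$. Otherwise we use $\ell|k|\le1$, which bounds the integral by $C|k|^{-1}\log K$.

Multiply by $k^2|\hat F_Q(k)|^2$, sum over $k$ and $Q$, and apply Lemma 7.1. We obtain
$$\Sigma_{m+1}\le C\log K\,\bigl(\Sigma_m+N^{-1}K^2\epsilon^2\bigr).$$
The number of steps from $m_0$ to $n$ is bounded, so $\Sigma_n\le N^{-1}K^{2+2\kappa}\epsilon^2$ for large $N$. The lemma follows from (6.6) and Chebyshev's inequality. ∎

## 8. Proof of Theorem 2.1

Let $\mathcal C_N$ be the set of $\omega\in\mathcal D$ whose interval $Q_m$ is good at every level $m\ge0$. This set is compact. By Lemmas 6.1 and 7.2, $|J\setminus\mathcal C_N|=o(1/N)$.

*The caustics.* Let $\omega\in\mathcal C_N$. By (6.4) and Lemma 6.2(c), $h_{Q_m}$ converges in $C^1$ to a diffeomorphism $h_\omega$, and $\eta_{Q_m}$ converges in $C^2$ to a function $\eta_\omega$. The limits depend continuously on $\omega$ and satisfy
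$$h_\omega'=1+o(1),\qquad\eta_\omega=\tfrac N2\omega^2+o(1/N),\qquad|\eta_\omega'|+|\eta_\omega''|=o(1).\tag{8.1}$$

Choose $S_\omega$ with $S_\omega'=(\eta_\omega\circ h_\omega)h_\omega'$, and put
$$G_\omega(\theta,\theta_1)=L(h_\omega(\theta),h_\omega(\theta_1))+S_\omega(\theta)-S_\omega(\theta_1).$$
By (6.3), $A_{Q_m}'$ and $B_{Q_m}$ tend to zero. Hence both first derivatives of $G_\omega$ vanish along $\theta_1=\theta+\omega$. This says that the graph of $\eta_\omega$ is invariant, and that $h_\omega$ conjugates the rotation by $\omega$ to the dynamics on it. The steps $x_1-x=\omega(1+o(1))$ lie in the range of Lemma 5.1, so this is an invariant curve of the billiard map.

By (5.1), (5.2) and (8.1), its depth function satisfies $y\asymp N^{-2}$ and $y''=O(1/N)$. By Lemma 3.1(ii), it defines a $C^2$ caustic with radius of curvature $\rho+o(1)$. This proves (i).

*Separation of the curves.* Put
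$$c(\omega)=\int_0^1\eta_\omega\,dx,\qquad I(\omega)=\int_0^1L(h_\omega(\theta),h_\omega(\theta+\omega))\,d\theta.$$
Let $\omega,\tilde\omega\in\mathcal C_N$. Write an orbit on the curve of frequency $\tilde\omega$ as $x_j=h_\omega(\theta_j)$, and put $v_j=\theta_{j+1}-\theta_j-\omega$. Then $\omega+v_j=\tilde\omega(1+o(1))$, and the average of the $v_j$ is $\tilde\omega-\omega$.

As in (6.8), $-\partial_1\partial_2G_\omega=N(\theta_1-\theta)+o(1)$ in the relevant range. Integrating twice, we find
$$G_\omega(\theta_j,\theta_{j+1})\ge I(\omega)-c(\omega)\omega+\tfrac12\mu v_j^2,\qquad\mu=N\min(\omega,\tilde\omega)-o(1).$$
Averaging over $j$ and using Jensen's inequality gives
$$I(\tilde\omega)-I(\omega)-c(\omega)(\tilde\omega-\omega)\ge\tfrac12\mu(\tilde\omega-\omega)^2.$$
Exchange the two frequencies and add. For $\omega<\tilde\omega$ the result is
$$c(\tilde\omega)-c(\omega)\ge(N\omega-o(1))(\tilde\omega-\omega).$$
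Hence $c(\mathcal C_N)$ has measure at least $(3/2-o(1))/N$. By (8.1), it lies in an $o(1/N)$-neighbourhood of $[1/(2N),2/N]$.

*The area estimate.* By (5.1), the area under our curve is
$$a=\int_0^{2\pi}y\,d\varphi=\frac{\lambda_N^3}{4N}\,c(\omega).$$
These values fill the interval $[\lambda^3/(8N^2),\lambda^3/(2N^2)]$ up to a set of measure $o(N^{-2})$. Let $N$ run through all large powers of 2. The resulting set $\mathcal A$ of values of $a$ has density one at $0$, and $\mathcal A\cup\{0\}$ is compact.

Our invariant curves have distinct irrational rotation numbers and minimal dynamics, so they are disjoint. The caustics are therefore disjoint and nested. They depend continuously on $a$, and the caustic with parameter $a$ has depth comparable to $a$ everywhere.

An interior point of the table that is near $\Gamma$ and on none of these caustics lies between the two caustics belonging to the ends of a gap of $\mathcal A$. If these have support functions $p_1>p_2$ and radii of curvature $\rho_1,\rho_2$, the area between them is
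$$\frac12\int_0^{2\pi}(p_1-p_2)(\rho_1+\rho_2)\,d\varphi.$$
This is at most $C$ times the length of the gap. Only gaps contained in $[0,Ct]$ concern points within distance $t$ of $\Gamma$, and their total length is $o(t)$. This proves (ii). ∎

## 9. Proof of Theorem 2.2

Let $\rho_0$ be the radius of curvature of $\Gamma_0$. After a dilation we may assume that $\int_0^{2\pi}\rho_0^{1/3}=4$. We shall choose a large number $\Lambda$ and then a large number $K_0$. Constants written $C$ or $O(\cdot)$ depend only on $\Gamma_0$. Those written $O_*(\cdot)$ may also depend on $\Lambda$ and $K_0$.

Fix a smooth function $\chi$ supported in $(3/4,9/4)$ and equal to 1 on $[1,2]$. Put
$$f=\sum_{K=4^i\ge K_0}f_K,\qquad f_K(t)=K^{-3/2}\chi(t)\cos(\pi Kt^2),\qquad g(x)=\Lambda^{-1}f(\Lambda^2x).$$
Since $|f_K^{(j)}|\le C_jK^{j-3/2}$, the function $g$ belongs to $C^{3/2}$. It is supported in $(0,3\Lambda^{-2})$. As $K_0\to\infty$, it tends to zero in $C^{r'}$ for every $r'<3/2$. In particular, we may assume $\|g\|_{C^1}\le1$.

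Define the Riemann–Stieltjes integrals
$$Z_\xi(x)=\int_0^xe^{2\pi i\xi t}\,dg'(t).$$

**Lemma 9.1.** *We have $|Z_\xi(x)|\le C\Lambda$ for all real $\xi$ and $x$. For every sufficiently large real $n$,*
$$\max\bigl(|Z_n(1)|,|Z_{2n}(1)|\bigr)\ge\Lambda.$$

**Proof.** With $\zeta=\xi/\Lambda^2$ we have
$$Z_\xi(x)=\Lambda\sum_K\int_0^{\Lambda^2x}e^{2\pi i\zeta t}f_K''(t)\,dt.$$
Here $f_K''=K^{1/2}\sum_\pm a_K^\pm(t)e^{\pm i\pi Kt^2}$, with amplitudes bounded in $C^1$. By van der Corput's second-derivative test [14, Ch. VIII], each integral is $O(1)$. By the first-derivative test, it is $O(K^{-1/2})$ unless $K/2\le|\zeta|\le3K$. That exception concerns at most two values of $K$, so the first assertion follows.

For one of $\xi=n$ and $\xi=2n$, the number $\zeta$ lies in an interval $[K,2K]$ with $K=4^i$. Integration by parts gives
$$Z_\xi(1)=-4\pi^2\Lambda\zeta^2\int e^{2\pi i\zeta t}f(t)\,dt.$$
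By stationary phase at $t=\zeta/K$, the term $f_K$ contributes $(\frac12+o(1))K^{-2}$ in modulus to this integral. For any other term $f_{K'}$, the derivatives of the phases are at least $c\max(K',\zeta)$ in modulus on the support of $\chi$. These terms contribute $O(\zeta^{-3})$ altogether. Thus $|Z_\xi(1)|\ge(2\pi^2-o(1))\Lambda$. ∎

*The table.* Let $X(\varphi)$ solve $X'=\rho_0(\varphi)^{1/3}e^{g(X)}$ with $X(0)=0$. Fix a nonzero smooth bump $\chi_1\ge0$, supported where $\int_0^\varphi\rho_0^{1/3}\in(7/4,9/4)$. For $0\le\varphi\le2\pi$ set
$$\rho(\varphi)=\rho_0(\varphi)e^{3g(X(\varphi))}+\chi_1(\varphi)(a_1\cos\varphi+a_2\sin\varphi),$$
and extend $\rho$ periodically. The closing condition $\int_0^{2\pi}\rho e^{i\varphi}d\varphi=0$ is a nondegenerate linear system for $a_1,a_2$. Its solution tends to zero as $K_0\to\infty$.

For large $K_0$, therefore, $\rho$ is the radius of curvature of a curve $\Gamma$ satisfying (H$_{7/2}$). This curve has the approximation and smoothness properties stated in the theorem.

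We now use the exact Lazutkin parameter $x=\int_0^\varphi\rho^{1/3}$, and regard $\mathcal L$ as a function of $(x,x_1)$. For $|x|\le3/2$ we have
$$u:=\tfrac13\log\rho=g+g_1,\qquad g_1(x)=\tfrac13\log\rho_0(\varphi(x)),\qquad\|g_1\|_{C^2}\le C.$$

Let $\mathcal K(t)=36\|t\|^2-3$. On $[0,1]$ this function is orthogonal to affine functions. So the solution of $\mathcal B''=\mathcal K$ with $\mathcal B(0)=\mathcal B'(0)=0$ is 1-periodic. Its Fourier coefficients are
$$b_k=\frac{9(-1)^{k+1}}{2\pi^4k^4}\qquad(k\ne0).$$

**Lemma 9.2.** *(i) For $|x|\le5/4$ and small $v>0$,*
$$24\,\mathcal L(x,x+v)=v^3+v^4\int_x^{x+v}\mathcal B\Bigl(\frac{t-x}v\Bigr)\,dg'(t)+O(v^5),$$
*and the integral is $O_*(v^{1/2})$.*

*(ii) If an orbit has a sufficiently small step $x_{j+1}-x_j=v$, then all its steps within $x$-distance 10 of that one equal $v\,(1+O_*(v^{1/2}))$.*

**Proof.** (i) Let $\bar u$ be the mean of $u$ on $[x,x+v]$. Since $d\varphi=e^{-u}dx$ and $\|u\|_{C^1}\le C$, we have
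$$2\vartheta=ve^{-\bar u}(1+O(v^2)),\qquad\varphi(x+tv)=\varphi(x)+2\vartheta t+O(v^2)\quad(0\le t\le1).$$
It follows that
$$\rho(\varphi(x)+2\vartheta t)=e^{3\bar u}\bigl(1+3(u(x+tv)-\bar u)+O(v^2)\bigr).$$
By (3.1),
$$\mathcal L=4\vartheta^3\int_0^1\|t\|^2\rho(\varphi(x)+2\vartheta t)\,dt+O(v^5).$$
Substituting the expansions above, we get
$$24\,\mathcal L=v^3+v^3\int_0^1\mathcal K(t)\,u(x+tv)\,dt+O(v^5).$$
The part $g_1$ of $u$ contributes $O(v^5)$, because $\mathcal K$ annihilates affine functions. For the part $g$, two integrations by parts give the stated formula. The Stieltjes integral equals
$$-\int_0^1\mathcal B'(t)\bigl(g'(x+tv)-g'(x)\bigr)\,dt=O_*(v^{1/2}).$$

(ii) Consider a line $(\varphi,y)$ and the step that leaves it or arrives at it. By (3.2), with the corresponding sign,
$$y=\frac{\vartheta^2\rho}2\Bigl(1\pm\frac{2\rho'}{3\rho}\vartheta+O_*(\vartheta^{3/2})\Bigr),\qquad v=2\vartheta\rho^{1/3}\Bigl(1\pm\frac{\rho'}{3\rho}\vartheta+O_*(\vartheta^{3/2})\Bigr).$$
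Here $\rho$ and $\rho'$ are evaluated at $\varphi$. For both signs, $y=\frac18\rho^{1/3}v^2(1+O_*(v^{3/2}))$. So consecutive steps have ratio $1+O_*(v^{3/2})$. Multiplying $O(1/v)$ such ratios gives (ii). ∎

We can now prove the theorem. Suppose that invariant curves contain lines of arbitrarily small depth. Take such a curve, and let $R$ be its induced homeomorphism in the variable $x$. By Lemma 9.2(ii), one of its orbits makes a full turn in small steps. Since $R$ is increasing, all steps on the curve are small.

Let $q_+$ and $q_-$ be the least positive integers with $R^{q_+}(0)\ge1$ and $R^{-q_-}(0)\le-1$, and put $n=(q_++q_-)/2$. We may assume that $n$ is as large as we wish.

For $x_0\in[0,R(0)]$, consider the orbit piece $x_j=R^j(x_0)$, $-q_-\le j\le q_+$. By monotonicity and Lemma 9.2(ii),
$$x_{\pm q_\pm}=\pm1+O(1/n),\qquad v_j:=x_{j+1}-x_j=n^{-1}\bigl(1+O_*(n^{-1/2})\bigr).\tag{9.1}$$

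*The action of a sequence.* Take any sequence satisfying (9.1), not necessarily an orbit. Let $\Theta$ be the piecewise affine function with $\Theta(x_j)=j$, and put
$$E=\int(\Theta'-n)^2\,dx.$$
We sum the formula of Lemma 9.2(i) over $j$. The error terms add up to $O(n^{-4})$. For the first term, the identity
$$v^3=n^{-3}+3n^{-2}(v-n^{-1})+(v+2n^{-1})(v-n^{-1})^2$$
shows that $n^4\sum v_j^3=C_0+(3+o(1))E$. Here $C_0$ depends only on $n$ and the two ends of the sequence.

In the second term we replace $v_j^4$ by $n^{-4}$. Since
$$\sum|nv_j-1|=\int|\Theta'-n|\,dx\le2E^{1/2},$$
this costs $n^{-4}O_*(n^{-1/2})E^{1/2}$. What remains is $n^{-4}$ times
$$\int\mathcal B(\Theta)\,dg'=\sum_{k\ne0}b_k\int_0^{3\Lambda^{-2}}e^{2\pi ik\Theta}\,dg'.$$

Write $\Theta(x)=\Theta(0)+nx+d(x)$. Then $d(0)=0$, and the variation of $d$ on $[0,3\Lambda^{-2}]$ is at most $2\Lambda^{-1}E^{1/2}$. Integration by parts and Lemma 9.1 give
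$$\int_0^{3\Lambda^{-2}}e^{2\pi ikd(x)}\,dZ_{kn}(x)=Z_{kn}(1)+O(|k|E^{1/2}).$$
Since $\sum|kb_k|<\infty$, we conclude that for large $n$
$$24n^4\sum_j\mathcal L(x_j,x_{j+1})=C_0+(3+o(1))E+\mathcal M(\Theta(0))+O(1+E^{1/2}),\tag{9.2}$$
where
$$\mathcal M(\alpha)=\sum_{k\ne0}b_kZ_{kn}(1)e^{2\pi ik\alpha}.$$
The constant in the error term of (9.2) does not depend on $\Lambda$. The function $\mathcal M$ is real and has mean zero, so Lemma 9.1 implies
$$\max\mathcal M-\min\mathcal M\ge|b_2|\Lambda.\tag{9.3}$$

*Comparison.* As $x_0$ moves from $0$ to $R(0)$, the phase $\Theta(0)$ of the orbit moves continuously from $0$ to $-1$. Choose $x_0$ so that $\mathcal M(\Theta(0))=\max\mathcal M$. Compare this orbit with the sequence
$$\tilde x_j=x_{-q_-}+\bar v\,(j+q_-+\alpha z_j),$$
where
$$\bar v=\frac{x_{q_+}-x_{-q_-}}{2n},\qquad z_j=\min\Bigl(1,\frac{2(j+q_-)}n,\frac{2(q_+-j)}n\Bigr),\qquad0\le\alpha\le1.$$
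The new sequence has the same ends and satisfies (9.1). It has $\tilde\Theta'=n+O(1)$, hence $\tilde E\le C$. Since $z_j=1$ for the points near $x=0$, we can choose $\alpha$ so that $\mathcal M(\tilde\Theta(0))=\min\mathcal M$.

By Lemma 3.1(i), the action of the orbit does not exceed that of $(\tilde x_j)$. So (9.2) and (9.3) give
$$2E+|b_2|\Lambda\le C(1+E^{1/2}).$$
This bounds $\Lambda$ by a constant that depends only on $\Gamma_0$. If $\Lambda$ was chosen larger than that constant, we have a contradiction. Hence the depths of the lines on all invariant curves are bounded below by some $y_*>0$.

Finally, a caustic that comes within distance $t$ of $\Gamma$ has a tangent line of depth at most $t$. So no caustic comes closer to $\Gamma$ than $y_*$. ∎
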